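\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\U}{\mathcal U}
\newcommand{\M}{\mathcal M}
\newcommand{\V}{\mathcal V}
\newcommand{\Hh}{\mathcal H}
\newcommand{\W}{\mathcal W}
\newcommand{\sV}{\mathsf V}
\newcommand{\sH}{\mathsf H}
\newcommand{\Ent}{\mathbf{Ent}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}
\title{\Large From Uniform Ergodicity to Isoperimetry\\
\large with applications to infinite products of H-type groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\noindent\textbf{Abstract}: {\em We prove that, for Gibbs measures with a bounded finite range interaction of any strength, the logarithmic Sobolev and Gaussian isoperimetric inequalities are both equivalent to uniform exponential ergodicity of the Glauber dynamics. For ferromagnets this identifies their range of validity with the weak mixing region.}}

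\tableofcontents

\section{Introduction}

The method of $U$-bounds \cite{HZ} gives coercive inequalities on spaces, such as H-type groups, where curvature is not bounded below. Inglis, Kontis and Zegarli\'nski \cite{IKZ} developed it for the first power of the gradient. Besides the logarithmic Sobolev inequality
\[
\Ent_\nu(f^2)\le C\,\nu|\nabla f|^2, \tag{$LS_2$}
\]
they obtained Bobkov's isoperimetric functional inequality \cite{Bo}
\[
\U_2(\nu f)\le \nu\sqrt{\U_2(f)^2+C|\nabla f|^2},\qquad 0\le f\le1, \tag{$IFI_2$}
\]
where $\U_2$ is the Gaussian isoperimetric profile. They also treated Gibbs measures on infinite products, provided the interaction is multiplied by a small constant. Their paper asks which non-product measures satisfy such inequalities, when inequalities with different powers of the gradient are equivalent, and which property of a semigroup corresponds exactly to isoperimetry. (Its question about heat kernels on more general groups has been settled in \cite{BY}.)

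We give an answer to these three questions for all bounded interactions of finite range. Let $P_t$ be the heat bath (Glauber) semigroup. Suppose that the one-site measure satisfies $IFI_2$ and that the interaction is Lipschitz. We show that $LS_2$ and $IFI_2$ are then each equivalent to \emph{uniform ergodicity},
\[
\|P_t\phi-\nu\phi\|_\infty\le C|\Delta|\,e^{-ct}\|\phi\|_\infty
\quad\text{for $\phi$ depending on the spins in $\Delta$},
\]
and to the \emph{approximate tensorisation} of entropy \cite{CMT},
\[
\Ent_\nu(f)\le C\sum_{i\in\Z^D}\nu\big(\Ent_{\E_i}(f)\big). \tag{$AT$}
\]
Here $\E_i$ is the conditional law of one spin given the others. The equivalence of the last two properties involves no gradient and holds for an arbitrary spin space.

The main step is that uniform ergodicity implies $AT$. For compact spins this is the converse of the theorem of Stroock and Zegarli\'nski \cite{SZ2} (see also \cite{HS}), which derives uniform ergodicity from $LS_2$ for a single infinite volume measure. The classical route to $LS_2$ goes through strong mixing, which is equivalent to $LS_2$ holding uniformly in the volume and the boundary condition \cite{SZ1}; see also \cite{LY,MO2,Ce,CP}. Strong mixing fails when a phase transition takes place along a wall, even if the bulk is unaffected \cite{Sh}. This is expected to happen for the Ising model in dimension $D\ge3$ at low temperature and small field \cite{MO1,SY}.

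Martinelli and Olivieri \cite{MO1} proved that ferromagnets are uniformly ergodic under weak mixing, which is insensitive to walls. To our knowledge it was not known whether $LS_2$ extends that far. We prove that it does. In particular the Ising model satisfies $LS_2$ exactly when $h\ne0$ or $\beta<\beta_c$. This was known for $D=2$ \cite{MOS,SS}, for $\beta<\beta_c$ \cite{BD,DSS}, and for large $\beta|h|$ \cite{MO1,MO2}.

On the isoperimetric side, $IFI_2$ was proved for weak interactions in \cite{Z,IKZ}. It was deduced from $LS_2$ in \cite{BL,F} by semigroup arguments resting on curvature bounds. Our deduction uses only conditional expectations.

The obstacle in the main step is that resampling a large cube may carry a change of one boundary spin all the way round the boundary. We therefore update the cube differently. We erase it, let the dynamics repair the damage for a time much shorter than its side, and remove the remaining error by rejection. This update preserves $\nu$ exactly and forgets the cube completely. Apart from a very rare event, it transmits a change of one spin only over a short distance. It can thus replace the conditional expectation in a sweeping scheme of the kind used in \cite{SZ1}. It also supplies canonical paths in the spirit of \cite{JS}.

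The paper is arranged as follows. In section 2 we derive $AT$ from uniform ergodicity. In section 3 we pass from $LS_2$ to isoperimetry. Section 4 returns from $AT$ to ergodicity and collects all the equivalences in Theorem \ref{summary}. Section 5 applies them to H-type groups and to ferromagnets. A known one-dimensional argument is recalled in the Appendix.

\section{Entropy inequalities from uniform ergodicity}

\paragraph{\textit{The Spin Space and the Lattice:}}
Let $(\M,\mu)$ be a standard Borel probability space and $\Omega=\M^{\Z^D}$. On $\Z^D$ we use the maximum norm. We write $B(i,r)$ for the cube of radius $r$ about $i$, and $\Lambda^r=\bigcup_{i\in\Lambda}B(i,r)$. A function on $\Omega$ \emph{lives on} $\Lambda$ if it depends only on $x_\Lambda$, and \emph{ignores} $\Lambda$ if it does not depend on $x_\Lambda$. It is \emph{local} if it is bounded, measurable and lives on a finite set.

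\paragraph{\textit{The Gibbs Measure:}}
Fix $M$ and an integer $R\ge1$. For finite $X\subset\Z^D$ let $\psi_X$ live on $X$, with $\|\psi_X\|_\infty\le M$, and $\psi_X=0$ if $\operatorname{diam}X>R$. Translation invariance is not assumed. For finite $\Lambda$, the kernel $\E_\Lambda$ redraws $x_\Lambda$ from the probability measure proportional to
\[
\exp\Big(-\sum_{X\cap\Lambda\ne\emptyset}\psi_X\Big)\,\mu^{\otimes\Lambda}(dx_\Lambda).
\]
Its density lives on $\Lambda^R$ and lies between $e^{-C|\Lambda|}$ and $e^{C|\Lambda|}$. Throughout, $\nu$ is a Gibbs measure, that is $\nu\E_\Lambda=\nu$ for all finite $\Lambda$. We write $\Ent f=\nu(f\log (f/\nu f))$, and $\|\cdot\|_p$ for the norm of $L^p(\nu)$ when $p<\infty$. Constants $c,C>0$ depend only on $D,R,M$ and on the hypotheses in force.

\paragraph{\textit{The Dynamics:}}
Each site $i$ carries a Poisson clock of rate one, and at each ring its spin is redrawn from $\E_i$. This defines $P_t$. If only the clocks in a finite set $\Lambda$ run, we obtain $P_t^\Lambda=\exp\big(t\sum_{i\in\Lambda}(\E_i-1)\big)$. These operators are symmetric in $L^2(\nu)$.

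A \emph{chain} is a sequence of rings at increasing times whose successive sites are within distance $R$. The expected number of chains of length $n$ in $[0,t]$ that begin, or end, at a given site is at most $((2R+1)^Dt)^n/n!$. Hence there is $v\ge4R$ such that, for $w\ge v\max(t,1)$,
\begin{equation}\label{chain}
\mathbb P\big(\text{a chain in $[0,t]$ meets both $B(i,R)$ and $B(i,w-R)^c$}\big)\le Ce^{-cw}.
\end{equation}
Given the clocks, the dynamics acts on a local function as a product of contractions $\E_i$, and the set on which the function lives grows only along chains. So if $\phi$ lives on $\Delta$ and $\Lambda\supset\Delta^w$, then
\begin{equation}\label{speed}
\|P_t^\Lambda\phi-P_t\phi\|_p\le C|\Delta|e^{-cw}\|\phi\|_p,\qquad p=1,\infty .
\end{equation}
We measure ergodicity by
\[
\delta(t)=\sup\big\{|\Delta|^{-1}\osc(P_t\phi):\ \Delta\ne\emptyset\text{ finite},\ \phi\text{ lives on }\Delta,\ \|\phi\|_\infty\le1\big\}.
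\]
Since $\|P_t\phi-\nu\phi\|_\infty\le\osc(P_t\phi)$, the Gibbs measure is unique if $\delta(t)\to0$.

Finally, put
\[
\sV_\Lambda(g)=\nu(g-\E_\Lambda g)^2,\qquad
\sH_\Lambda(f)=\nu\Big(f\log\frac f{\E_\Lambda f}\Big),
\]
\[
\V_L=\sum_i\sV_{B(i,L)},\qquad \V=\V_0=\sum_i\sV_i,\qquad \Hh=\sum_i\sH_i .
\]
The spectral theorem and the bound $(1-e^{-s})^2\le s$ give
\begin{equation}\label{spec}
\|g-P_t^\Lambda g\|_2^2\le t\sum_{i\in\Lambda}\sV_i(g).
\end{equation}

\begin{theorem}\label{main}
Suppose that $t^n\delta(t)\to0$ as $t\to\infty$ for every $n$. Then $AT$ holds: $\Ent f\le C\,\Hh(f)$ for all local $f\ge0$.
\end{theorem}

We begin with two elementary lemmas, which do not use the hypothesis.

\begin{lemma}\label{basic}
Let $f\ge0$ be local.
\begin{itemize}
\item[{\rm(a)}] $\sV_\Lambda$ and $\sH_\Lambda$ increase with $\Lambda$, and $\sV_\Lambda(\sqrt f)\le\sH_\Lambda(f)$.
\item[{\rm(b)}] $\sV_\Lambda\le e^{C|\Lambda|}\sum_{i\in\Lambda}\sV_i$ and $\sH_\Lambda\le e^{C|\Lambda|}\sum_{i\in\Lambda}\sH_i$.
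\item[{\rm(c)}] Let $T$ be a Markov kernel that preserves $\nu$ and maps functions ignoring $\Lambda'$ to functions ignoring $\Lambda$. Then $\sV_\Lambda(\sqrt{Tf})\le\sV_{\Lambda'}(\sqrt f)$ and $\sH_\Lambda(Tf)\le\sH_{\Lambda'}(f)$.
\end{itemize}
\end{lemma}

\begin{proof}
$\sV_\Lambda(\sqrt f)$ and $\sH_\Lambda(f)$ are the minima, over $h\ge0$ ignoring $\Lambda$, of
\[
\nu(\sqrt f-\sqrt h)^2\qquad\text{and}\qquad \nu\big(f\log(f/h)-f+h\big).
\]
The first integrand is at most the second, and both are convex in $(f,h)$. This gives (a) and, by Jensen's inequality, (c). Part (b) holds with constant $1$ for $\mu^{\otimes\Lambda}$, and transfers to $\E_\Lambda$ by the bounded perturbation lemma of \cite{HS}.
\end{proof}

Let $\Gamma_1,\dots,\Gamma_r$ be the cosets of $(2R+1)\Z^D$. Each cube $B(i,R)$ contains exactly one site of each coset $\Gamma$. Thus $\E_\Gamma=\prod_{j\in\Gamma}\E_j$ integrates against a product measure, and for $i\notin\Gamma$ at most one factor depends on $x_i$. Define the \emph{sweep} $K=\E_{\Gamma_r}\cdots\E_{\Gamma_1}$.

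\begin{lemma}\label{sweep}
For local $f\ge0$,
\[
\V(\sqrt{Kf})\le C\,\V(\sqrt f),\qquad
\Ent f-\Ent Kf\le C\,\Hh(f),\qquad
\Hh(Kf)\le C\,\V(\sqrt{Kf}).
\]
\end{lemma}

\begin{proof}
$\E_\Gamma$ maps functions ignoring $B(i,R)$ to functions ignoring $i$. By Lemma \ref{basic}, it increases $\V(\sqrt f)$ and $\Hh(f)$ by at most a constant factor. Tensorisation for product measures gives $\Ent f-\Ent\E_\Gamma f\le\sum_{j\in\Gamma}\sH_j(f)$. The first two bounds follow.

Let $i\in\Gamma_s$. After the $s$-th step of the sweep the function ignores $i$, and each later step has one factor depending on $x_i$, with density bounded above and below. So $h=Kf$ changes by at most a bounded factor when $x_i$ is changed. Therefore
$\Ent_{\E_i}h\le\operatorname{Var}_{\E_i}(h)/\E_ih\le C\operatorname{Var}_{\E_i}(\sqrt h)$.
\end{proof}

For the rest of the section we assume the hypothesis of Theorem \ref{main}. For an integer $L$ set
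\[
t=L^{1/(4D+2)},\qquad w=\lceil vt\rceil,\qquad \varepsilon_L=L^D\big(\delta(t)+e^{-cw}\big),
\]
with $c$ as in \eqref{chain}. Then $\varepsilon_L$ decays faster than any power of $L$. We take $L$ so large that $5w\le L$.

\begin{lemma}\label{heal}
Let $\phi\ge0$ be bounded and live on $\Delta$, and let $\Delta^w\subset\Lambda\subset B(k,2L)$. Then
\[
P_t^\Lambda\phi\le\nu\phi+C\varepsilon_L\|\phi\|_\infty,
\qquad
\|P_t^\Lambda\phi-\nu\phi\|_1\le C\varepsilon_L\,\nu\phi .
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{speed} and the definition of $\delta$. For the second, let $\chi$ be the sign of $P^\Lambda_t\phi-\nu\phi$, which lives on $\Lambda^R$. By \eqref{speed} with $p=1$, the norm is at most $C\varepsilon_L\nu\phi$ plus
\[
\nu\big(\chi\,(P_t\phi-\nu\phi)\big)=\nu\big(\phi\,(P_t\chi-\nu\chi)\big)\le|\Lambda^R|\,\delta(t)\,\nu\phi .\qedhere
\]
\end{proof}

It matters that the second bound does not involve $\|\phi\|_\infty$, which will be exponentially large.

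We now construct the update described in the Introduction. For a centre $k$ let
\[
B=B(k,L),\quad \Lambda_1=B(k,L+2w),\quad \Lambda_2=B(k,L+4w),\quad \Lambda_3=\Lambda_2^R\subset B(k,2L).
\]
For $A\subset B$ let $\phi_A$ be the reciprocal of the density of $\E_A$ with respect to $\mu^{\otimes A}$, and put $p_A=P_t^{\Lambda_1}\phi_A$. The function $p_A$ lives on $\Lambda_1^R$. Since $\E_A\phi_A=1$, we have $\E_{\Lambda_1}p_A=1$. By Lemma \ref{heal},
\begin{equation}\label{pA}
\|p_A-1\|_1\le C\varepsilon_L .
\end{equation}
Let $W_A$ be the Markov kernel that performs the following steps in order.
\begin{enumerate}
\item Replace the spins in $A$ by independent samples from $\mu$.
\item Run the dynamics in $\Lambda_1$ for time $t$.
\item Keep the resulting configuration $y$ with probability $\min(1,1/p_A(y))$. Otherwise \emph{reject} it, and redraw the spins in $\Lambda_1$ from the probability measure proportional to $(1-p_A)_+\,\E_{\Lambda_1}(y,\cdot)$. (If this measure vanishes, leave $y$ unchanged.)
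\item Run the dynamics in $\Lambda_2$ for time $t$.
\end{enumerate}
If the input has law $\nu$, then the law is $\phi_A\nu$ after step 1 and $p_A\nu$ after step 2. As $\E_{\Lambda_1}(p_A-1)_+=\E_{\Lambda_1}(1-p_A)_+$, the law after step 3 is
\[
\min(p_A,1)\,\nu+(1-p_A)_+\,\nu=\nu .
\]
By \eqref{pA}, rejection has probability at most $C\varepsilon_L$. Thus $W_A$ preserves $\nu$. It changes only spins in $\Lambda_2$ and reads only spins in $\Lambda_3$. Moreover $W_Ag$ ignores $A$ for every $g$.

\begin{lemma}\label{couple}
Put $\mathsf R_i(g)=4\sV_{B(i,2w)}(g)+C\varepsilon_L\sV_{\Lambda_3}(g)$, with a suitable $C$. For local $f\ge0$ and $g$,
\begin{align}
\sV_i(\sqrt{W_Bf})&\le\mathsf R_i(\sqrt f) &&\text{if } i\in\Lambda_3,\label{c1}\\
\|W_Ag-W_{A\cup\{i\}}g\|_2^2&\le\mathsf R_i(g) &&\text{if } A\cup\{i\}\subset B.\label{c2}
\end{align}
\end{lemma}

\begin{proof}
Let $X$ have law $\nu$. For \eqref{c1}, obtain $X'$ by redrawing $X_i$ from $\E_i$, and feed both $X$ and $X'$ to $W_B$. For \eqref{c2}, put $X'=X$, and feed $X$ to $W_A$ and $X'$ to $W_{A\cup\{i\}}$. Call the configurations after step 3 $Y,Y'$, and the outputs $Z,Z'$. Each of these four has law $\nu$. It suffices to couple the two runs so that
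\begin{equation}\label{goal}
\mathbf E\big(g(Z)-g(Z')\big)^2\le\mathsf R_i(g).
\end{equation}
Indeed \eqref{c2} then follows from Jensen's inequality. For \eqref{c1} take $g=\sqrt f$. The triangle inequality in $L^2$, conditionally on $(X,X')$, gives
\[
2\,\sV_i(\sqrt{W_Bf})=\mathbf E\big(\sqrt{W_Bf(X)}-\sqrt{W_Bf(X')}\big)^2\le\mathbf E\big(g(Z)-g(Z')\big)^2 .
\]

In step 1 use the same new spins, so that afterwards the two copies differ at most at $i$. In steps 2 and 4 use the same clocks. When a clock rings at $j$, draw the same spin if the copies agree on $B(j,R)\setminus\{j\}$, and independent spins otherwise. Disagreements then spread only along chains.

If $i\notin\Lambda_1^R$, steps 1--3 do not read $x_i$. We perform them identically and put $F=\emptyset$. If $i\in\Lambda_1^R$, we perform step 3 independently, and let $F$ be the event that one of the copies is rejected or that a disagreement leaves $B(i,w)$ in step 2. In both cases $\mathbb P(F)\le C\varepsilon_L$, by \eqref{chain} and \eqref{pA}.

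Let $F'$ be the event that a chain of step 4 leads from $B(i,w+R)$ out of $B(i,2w)$. By \eqref{chain} and a union bound, $\mathbb P(F')\le C\varepsilon_L$.

Outside $F\cup F'$, the outputs agree off $B(i,2w)$. Subtracting $\E_{B(i,2w)}g$ from $g$, we see that this event contributes at most $4\sV_{B(i,2w)}(g)$ to \eqref{goal}. The outputs always agree off $\Lambda_3$, so with $G=(g-\E_{\Lambda_3}g)^2$ we always have
\[
\big(g(Z)-g(Z')\big)^2\le2G(Z)+2G(Z').
\]
Given the clocks of step 4, $Z$ still has law $\nu$. Hence $\mathbf E[G(Z);F']\le C\varepsilon_L\,\nu G$.

It remains to treat $F$ when $i\in\Lambda_1^R$. Let $m(y)=\mathbb P(F\mid Y=y)$ and $\Delta=\Lambda_1\cup\{i\}$. Up to the end of step 3, the coupling changes only spins in $\Delta$ and reads only spins in $\Delta^R$. The law of $X_\Delta$ given $X_{\Delta^c}$ depends only on $X_{\Delta^R\setminus\Delta}$. The same is therefore true of the joint law of $(Y_\Delta,\mathbf 1_F)$ given $X_{\Delta^c}=Y_{\Delta^c}$. So $m$ has a version living on $\Delta^R$, with $0\le m\le1$ and $\nu m\le C\varepsilon_L$. Since $(\Delta^R)^w\subset\Lambda_2$, Lemma \ref{heal} gives $P_t^{\Lambda_2}m\le C\varepsilon_L$ everywhere. By symmetry of $P_t^{\Lambda_2}$,
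\[
\mathbf E[G(Z);F]=\nu\big(m\,P_t^{\Lambda_2}G\big)=\nu\big(G\,P_t^{\Lambda_2}m\big)\le C\varepsilon_L\,\nu G .
\]
The same estimates hold for $Z'$. As $\nu G=\sV_{\Lambda_3}(g)$, this proves \eqref{goal}.
\end{proof}

The first use of this lemma is to replace the exponential constant of Lemma \ref{basic}(b) by a polynomial one, after summing over the position of the cube.

\begin{proposition}\label{poly}
For every $L\ge1$ and every local $g$, we have $\V_L(g)\le CL^{4D}\,\V(g)$.
\end{proposition}

\begin{proof}
Let $L$ be large. Add the sites of $B$ one at a time, $\emptyset=A_0\subset\dots\subset A_{|B|}=B$. Since $W_Bg$ ignores $B$,
\[
\sV_B(g)^{1/2}\le\|g-W_Bg\|_2\le\|g-W_\emptyset g\|_2+\sum_{n=1}^{|B|}\|W_{A_{n-1}}g-W_{A_n}g\|_2 .
\]
Here $W_\emptyset=P_t^{\Lambda_1}P_t^{\Lambda_2}$, because $p_\emptyset=1$. By \eqref{spec} and \eqref{c2},
\[
\sV_B(g)\le8t\sum_{i\in\Lambda_2}\sV_i(g)+2|B|\sum_{i\in B}\mathsf R_i(g).
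\]
Summing over the centre $k$, and using $t\le L$ and $\V\le\V_{2w}$, we get
\begin{equation}\label{rec}
\V_L(g)\le CL^{2D}\,\V_{2w}(g)+CL^{2D}\varepsilon_L\,\V_{2L}(g).
\end{equation}
Let $a=\sup_{L\ge1}L^{-4D}\V_L(g)$. This is finite, since only $O(L^D)$ cubes of radius $L$ meet the set on which $g$ lives. By \eqref{rec}, there is $L_0$ independent of $g$ such that
\[
L^{-4D}\V_L(g)\le Ca\big(w^{4D}L^{-2D}+L^{2D}\varepsilon_L\big)\le a/2\qquad\text{for }L\ge L_0 .
\]
For $L<L_0$, Lemma \ref{basic}(b) gives $\V_L(g)\le C\V(g)$. Hence $a\le C\V(g)$.
\end{proof}

The second use is a contraction estimate.

\begin{proposition}\label{contract}
For every $\epsilon>0$ there is $L$ with the following property. For each local $f\ge0$ there is a $\nu$-preserving Markov kernel $\W$ such that
\[
\V(\sqrt{\W f})\le\epsilon\,\V(\sqrt f),\qquad
\Hh(\W f)\le C_L\Hh(f),\qquad
\Ent f-\Ent\W f\le C_L\Hh(f).
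\]
If $f$ lives on $\Delta$, then $\W f$ lives on $\Delta^{4L}$.
\end{proposition}

\begin{proof}
Tile $\Z^D$ periodically by translates of $\Lambda_3$. Let $\W$ be the product over the tiles of the corresponding kernels $W_B$. The factors commute, since each reads only its own tile, and finitely many of them act on a local function. The last assertion is clear.

Let $i$ lie in the tile with central cube $B$. The other factors preserve the property of ignoring $i$, so Lemma \ref{basic}(c) gives
$\sV_i(\sqrt{\W f})\le\sV_i(\sqrt{W_Bf})$.
This vanishes if $i\in B$, and otherwise it is bounded by \eqref{c1}. A given site lies outside the central cube of its tile for a fraction at most $Cw/L$ of the shifts of the tiling. So the average of $\V(\sqrt{\W f})$ over these shifts is at most
\[
C\,\frac wL\,\V_{2w}(\sqrt f)+C\varepsilon_L\V_{4L}(\sqrt f)
\le C\Big(\frac{w^{4D+1}}L+L^{4D}\varepsilon_L\Big)\V(\sqrt f),
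\]
by Proposition \ref{poly}. The coefficient tends to $0$ as $L\to\infty$. We fix $L$ so that it is at most $\epsilon$, and choose a shift that does no worse than the average.

The second bound follows from Lemma \ref{basic}(b) and (c), as $\W$ preserves the property of ignoring a tile.

For the third, let $\E_*$ be the product of the kernels $\E_{\Lambda_2}$ over the tiles. The cubes $\Lambda_2$ are more than $R$ apart, so $\E_*$ is the conditional expectation given the spins outside them, and it integrates against a product measure. Since $\W$ preserves $\nu$ and does not change those spins, $\E_*\W f=\E_*f$ almost surely. Therefore
\[
\Ent f-\Ent\W f\le\Ent f-\Ent\E_*f\le\sum_{\text{tiles}}\sH_{\Lambda_2}(f)\le C_L\Hh(f).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $\epsilon$ so that $C\epsilon\le\frac12$, where $C$ is the constant of Lemma \ref{sweep}, and fix the corresponding $L$. Let $f_0=Kf$ and $f_{n+1}=K\W_nf_n$, where $\W_n$ is the kernel that Proposition \ref{contract} provides for $f_n$. Then
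\[
\V(\sqrt{f_n})\le2^{-n}\,\V(\sqrt{f_0})\le C2^{-n}\,\Hh(f).
\]
Each $f_n$ is the image of a non-negative function under $K$. Lemma \ref{sweep} and Proposition \ref{contract} thus give
\[
\Ent f_n-\Ent f_{n+1}\le C\Hh(f_n)\le C\V(\sqrt{f_n})\le C2^{-n}\Hh(f).
\]
We also have $\Ent f-\Ent f_0\le C\Hh(f)$. So it only remains to show that $\Ent f_n\to0$.

The functions $g_n=\sqrt{f_n}$ are uniformly bounded and live on sets of cardinality $O(n^D)$. Letting $\Lambda\uparrow\Z^D$ in \eqref{spec}, we get
\[
\|g_n-\nu g_n\|_2\le\|g_n-P_ng_n\|_2+\osc(P_ng_n)\le\sqrt{n\V(g_n)}+O\big(n^D\delta(n)\big)\longrightarrow0 .
\]
Hence $f_n\to\nu f$ boundedly in probability, and $\Ent f_n\to0$.
\end{proof}

\section{Isoperimetric inequalities}

In this section $(\M,d)$ is a complete separable metric space. Test functions are local and Lipschitz in each variable. We write $|\nabla_if|$ for the local Lipschitz constant in the variable $x_i$, and $|\nabla f|^2=\sum_i|\nabla_if|^2$. On a Carnot group with its control distance, $|\nabla_if|$ equals the length of the sub-gradient almost everywhere. We assume:
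\begin{equation}
\text{$\mu$ satisfies $IFI_2$, and each $\psi_X$ is $M$-Lipschitz in each variable.}\tag{H}
\end{equation}
By Lemma \ref{BM}, the one-site measures $\E_j$ then satisfy $IFI_2$, $LS_2$ and Cheeger's inequality $\E_j|f-\E_jf|\le C\E_j|\nabla_jf|$, uniformly in $j$ and in the other spins.

\begin{lemma}\label{grad}
Let $\Gamma$ be one of the cosets $\Gamma_s$. For $j\in\Gamma$ put $N_j=\E_j|\E_{\Gamma\setminus\{j\}}f-\E_\Gamma f|$. If $i\notin\Gamma$ and $j$ is the site of $\Gamma$ in $B(i,R)$, then
\begin{equation}\label{g1}
|\nabla_i\E_\Gamma f|\le\E_\Gamma|\nabla_if|+CN_j .
\end{equation}
Moreover $N_j\le C\E_\Gamma|\nabla_jf|$, and for $f\ge0$,
\begin{equation}\label{g2}
\sum_{j\in\Gamma}N_j^2\le2\,\E_\Gamma f\cdot\Ent_{\E_\Gamma}f .
\end{equation}
\end{lemma}

\begin{proof}
Change $x_i$ to $x_i'$, and write $f'$ for $f$ evaluated with $x_i'$. Only the factor $\E_j$ of $\E_\Gamma$ changes. It is multiplied by a density $1+\sigma$, with $\E_j\sigma=0$ and $|\sigma|\le Cd(x_i,x_i')$. The increment of $\E_\Gamma f$ is therefore
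\[
\E_\Gamma\big[(1+\sigma)(f'-f)\big]+\E_j\big[\sigma\,(\E_{\Gamma\setminus\{j\}}f-\E_\Gamma f)\big].
\]
Dividing by $d(x_i,x_i')$ and using Fatou's lemma gives \eqref{g1}. The bound on $N_j$ is Cheeger's inequality for $\E_j$.

Pinsker's inequality gives $N_j^2\le2\,\E_\Gamma f\cdot\Ent_{\E_j}(\E_{\Gamma\setminus\{j\}}f)$. Under a product measure, the entropies of the one-site marginals add up to at most the total entropy. This gives \eqref{g2}.
\end{proof}

The sweep has a smoothing property, which turns $LS_2$ into a strict contraction of entropy.

\begin{proposition}\label{sdpi}
Assume {\rm(H)} and that $\nu$ satisfies $LS_2$. Then there is $\theta<1$ such that
\begin{equation}\label{E}
\Ent Kf\le\theta\,\Ent f\qquad\text{for all local }f\ge0 .
\end{equation}
\end{proposition}

\begin{proof}
By bounded approximation we may assume that $f$ is Lipschitz and bounded away from $0$. Put $f_0=f$, $f_s=\E_{\Gamma_s}f_{s-1}$, $I_0=0$ and
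\[
I_s=\sum_{i\in\Gamma_1\cup\dots\cup\Gamma_s}\nu\big(|\nabla_if_s|^2/f_s\big).
\]
The terms with $i\in\Gamma_s$ vanish. For the others we use \eqref{g1}, \eqref{g2} and the inequality $(\E_\Gamma|\nabla_if|)^2\le\E_\Gamma f\cdot\E_\Gamma(|\nabla_if|^2/f)$. This gives
\[
I_s\le2I_{s-1}+C\big(\Ent f_{s-1}-\Ent f_s\big).
\]
Hence $4\nu|\nabla\sqrt{Kf}|^2=I_r\le C(\Ent f-\Ent Kf)$. Applying $LS_2$ to $\sqrt{Kf}$ yields $\Ent Kf\le C(\Ent f-\Ent Kf)$, which is \eqref{E}.
\end{proof}

\begin{theorem}\label{iso}
Assume {\rm(H)}. If $\nu$ satisfies $LS_2$, then it satisfies $AT$ and $IFI_2$.
\end{theorem}

\begin{proof}
$AT$ follows from \eqref{E} and the second bound of Lemma \ref{sweep}.

Let $0\le f\le1$. Since $IFI_2$ tensorises \cite{Bo}, we have $\U_2(\E_\Gamma f)\le\E_\Gamma(\U_2(f)+C|\nabla f|)$. Lemma \ref{grad} and Minkowski's inequality give $|\nabla\E_\Gamma f|\le C\E_\Gamma|\nabla f|$. Iterating over the cosets,
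\begin{equation}\label{up}
\nu\,\U_2(Kf)\le\nu\,\U_2(f)+C\nu|\nabla f| .
\end{equation}

To bound the left-hand side from below, put $g=Kf$ and $a=\nu f$. Replacing $f$ by $1-f$ if necessary, we may assume $0<a\le\frac12$. Since $\Ent f\le a\log(1/a)$, inequality \eqref{E} gives
\[
\nu\big(g\log(1/g)\big)\ge(1-\theta)\,a\log(1/a).
\]
Choose $N\ge2$ with $N2^{1-N}\le(1-\theta)/2$. Where $g<a^N$, the integrand is at most $Na^N\log(1/a)$, which is at most half of the right-hand side. Recall that $\U_2$ is symmetric about $\frac12$ and comparable to $s\sqrt{\log(1/s)}$ on $(0,\frac12]$. So where $g\ge a^N$ we have
\[
g\log(1/g)\le C\sqrt{\log(1/a)}\;\U_2(g).
\]
It follows that $\nu\,\U_2(g)\ge c\,\U_2(a)$. Together with \eqref{up} this gives
$\U_2(\nu f)\le C\nu(\U_2(f)+|\nabla f|)$, and Lemma \ref{BM} yields $IFI_2$.
\end{proof}

The stronger profiles considered in \cite{IKZ} are inherited in the same way. For $q\in(1,2]$ let $\Phi(x)=x\log^{1/q}(1+x)$. Let $\U_q$ be the profile used there, which is symmetric and comparable to $s\log^{1/q}(1/s)$ on $(0,\frac12]$.

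\begin{theorem}\label{isoq}
Assume {\rm(H)} and that $\nu$ satisfies $LS_2$.
\begin{itemize}
\item[{\rm(a)}] If $\mu$ satisfies the inequality $LS_q$, namely $\Ent_\mu|f|^q\le C\mu|\nabla f|^q$, then $\Ent|f|^q\le C\nu\sum_i|\nabla_if|^q$.
\item[{\rm(b)}] If $\mu$ satisfies the $L_1\Phi$-entropy inequality $\mu\Phi(f)-\Phi(\mu f)\le C\mu|\nabla f|$ for $f\ge0$, then
\[
\nu\sum_i|\nabla_if|\ge c\int_{\mathbb R}\U_q\big(\nu(f>s)\big)\,ds .
\]
\end{itemize}
\end{theorem}

\begin{proof}
Both hypotheses pass from $\mu$ to $\E_i$ by bounded perturbation. So (a) follows from $AT$.

For (b), apply the one-site inequality successively at the sites of a coset, and use Lemma \ref{grad} as in \eqref{up}. For $h\ge0$ this gives
\[
\nu\Phi(h)-\nu\Phi(Kh)\le C\nu\sum_i|\nabla_ih| .
\]
Let $\sigma$ be the image under $f$ of the measure $\sum_i|\nabla_if|\,\nu$, and let $\sigma'$ be the density of its absolutely continuous part. Put $a=\nu(f>s)$, take $h=a^{-1}\min(1,(f-s)_+/\epsilon)$ and let $\epsilon\downarrow0$. For almost every $s$ with $a>0$ we obtain
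\[
Ca^{-1}\sigma'(s)\ge\log^{1/q}(1+1/a)-\nu\Phi(g),\qquad g=a^{-1}K\mathbf 1_{\{f>s\}} .
\]
Here $\nu g=1$. By Jensen's inequality for the measure $g\nu$ and by \eqref{E},
\[
\nu\Phi(g)\le\big(\nu(g\log(1+g))\big)^{1/q}\le\big(\theta\log(1/a)+1\big)^{1/q}.
\]
Thus $\sigma'(s)\ge c\,\U_q(a)$ when $a$ is below a constant $a_0>0$. The case $1-a<a_0$ is symmetric. In the remaining range $\U_q$ and $\U_2$ are comparable, and we use Theorem \ref{iso}, \eqref{coarea} and $|\nabla f|\le\sum_i|\nabla_if|$. Integration in $s$ completes the proof.
\end{proof}

\section{Consequences of entropy tensorisation}

We return to an arbitrary spin space and prove the converse of Theorem \ref{main}. The argument is that of \cite{HS,SZ2}, adapted to spins that need not be compact.

\begin{theorem}\label{converse}
If some Gibbs measure $\nu$ satisfies $AT$, then $\delta(t)\le Ce^{-ct}$.
\end{theorem}

\begin{proof}
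Let $f$ be local and bounded away from $0$, and put $f_s=P_s^\Lambda f$ with $\Lambda=B(0,n)$. By Jensen's inequality and $AT$,
\[
-\frac d{ds}\Ent f_s=\sum_{i\in\Lambda}\nu\big((f_s-\E_if_s)\log f_s\big)
\ge c\,\Ent f_s-\sum_{i\in\Lambda^R\setminus\Lambda}\sH_i(f_s).
\]
By \eqref{chain}, the dependence of $f_s$ on a site outside $\Lambda$ is exponentially small in $n$, uniformly for $s\le t$. So the last sum tends to $0$ as $n\to\infty$, and
\begin{equation}\label{decay}
\Ent P_tf\le e^{-ct}\Ent f .
\end{equation}

Now let $\phi$ live on $\Delta$, with $\|\phi\|_\infty\le1$. Let $t\ge1$ and $w=\lceil vt\rceil$. By \eqref{speed}, $P_t\phi$ is uniformly within $C|\Delta|e^{-ct}$ of a function living on $\Delta'=\Delta^{w+R}$, and $|\Delta'|\le C|\Delta|t^D$.

Start the dynamics at any $x$. Except on an event of probability $|\Delta'|e^{-t}$, every clock in $\Delta'$ rings before time $t$. At its last ring each spin is drawn from a law whose density with respect to $\mu$, given the past, lies between $e^{-C}$ and $e^C$. So, conditionally on all these clocks having rung, the spins in $\Delta'$ at time $t$ have a density $f$ with respect to the marginal of $\nu$, and $|\log f|\le C|\Delta'|$. Consequently
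\[
|P_{2t}\phi(x)-\nu(fP_t\phi)|\le C|\Delta'|e^{-ct}.
\]
By symmetry, Pinsker's inequality and \eqref{decay},
\[
|\nu(fP_t\phi)-\nu\phi|\le\|P_tf-1\|_1\le\big(C|\Delta'|e^{-ct}\big)^{1/2}.
\]
The theorem follows after decreasing $c$.
\end{proof}

\begin{corollary}\label{wm}
Under $AT$ the Gibbs measure is unique and weakly mixing: if $\phi$ lives on $\Delta$ and $\Lambda\supset\Delta^w$ is finite, then $\|\E_\Lambda\phi-\nu\phi\|_\infty\le C|\Delta|e^{-cw}\|\phi\|_\infty$.
\end{corollary}

\begin{proof}
Write $\E_\Lambda\phi=\E_\Lambda P_t^\Lambda\phi$ with $t=w/v$, and use \eqref{speed} and Theorem \ref{converse}.
\end{proof}

We can now put the implications together.

\begin{theorem}\label{summary}
Let $\nu$ be a Gibbs measure for a bounded interaction of finite range, with an arbitrary spin space. The following are equivalent:
\begin{itemize}
\item[{\rm(i)}] $\delta(t)$ decays faster than any power of $t$;
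\item[{\rm(ii)}] $\delta(t)$ decays exponentially;
\item[{\rm(iii)}] $\nu$ satisfies $AT$.
\end{itemize}
If $\M$ is finite and $\mu$ has full support, they are also equivalent to
\begin{itemize}
\item[{\rm(iv)}] the logarithmic Sobolev inequality $\Ent(g^2)\le C\,\V(g)$ for the Glauber dynamics.
\end{itemize}
If {\rm(H)} holds, {\rm(i)--(iii)} are also equivalent to each of
\begin{itemize}
\item[{\rm(v)}] $\nu$ satisfies $LS_2$;
\item[{\rm(vi)}] $\nu$ satisfies $IFI_2$.
\end{itemize}
\end{theorem}

\begin{proof}
Theorems \ref{main} and \ref{converse} give (i) $\Rightarrow$ (iii) $\Rightarrow$ (ii), and (ii) $\Rightarrow$ (i) is trivial. For finite $\M$, the quantities $\sH_i(g^2)$ and $\sV_i(|g|)$ are comparable and $\sV_i(|g|)\le\sV_i(g)$, so (iii) $\Leftrightarrow$ (iv). Under (H), the one-site $LS_2$ gives (iii) $\Rightarrow$ (v). Theorem \ref{iso} gives (v) $\Rightarrow$ (iii) and (v) $\Rightarrow$ (vi). Finally (vi) $\Rightarrow$ (v) by Lemma \ref{BM}.
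\end{proof}

\section{Application of results}

\noindent\textbf{H-type groups.}
Let $\mathbb G$ be an H-type group with Carnot--Carath\'eodory distance $d$. Let $\mu_p$ be the probability measure proportional to $e^{-\alpha d^p}d\lambda$, where $\lambda$ is Haar measure, $\alpha>0$, $p\ge2$ and $\frac1p+\frac1q=1$. By \cite[Theorem 5.6]{IKZ}, $\mu_p$ satisfies $IFI_2$, $LS_q$ and the $L_1\Phi$-entropy inequality. Theorems \ref{summary} and \ref{isoq} therefore give the following.

\begin{theorem}\label{Htype}
Let $\nu$ be a Gibbs measure on $\mathbb G^{\Z^D}$ with one-site measure $\mu_p$ and a finite range interaction that is uniformly bounded and Lipschitz. Then $LS_2$, $IFI_2$ and uniform ergodicity are equivalent. When they hold, $\nu$ is the only Gibbs measure, and it satisfies $LS_q$ and the isoperimetric inequality of Theorem \ref{isoq}(b).
\end{theorem}

This replaces the small coupling assumption in \cite[section 6]{IKZ} by a condition that is necessary and sufficient for $IFI_2$.

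\medskip
\noindent\textbf{Ferromagnets.}
For these the criterion can be stated without any dynamics. Let $u:\M\to[-1,1]$ be measurable and take both values $\pm1$. Write $u_i=u(x_i)$ and consider
\[
\psi_{\{i,j\}}=-J_{ij}u_iu_j,\qquad \psi_{\{i\}}=-h_iu_i,
\]
where the $J_{ij}\ge0$ are bounded and of finite range, and the $h_i$ are bounded. If $\M=\mathbb G$ and $u$ is Lipschitz, Theorem \ref{Htype} applies. Denote by $\pm$ configurations with $u_i\equiv\pm1$, and set
\[
\zeta(L)=\sup_i\big(\E_{B(i,L)}u_i(+)-\E_{B(i,L)}u_i(-)\big).
\]

\begin{theorem}\label{ferro}
Statements {\rm(i)--(iii)} of Theorem \ref{summary} hold if and only if $\zeta(L)=O(L^{-D-\kappa})$ for some $\kappa>0$. In that case $\zeta$ decays exponentially.
\end{theorem}

\begin{proof}
Necessity and the last statement follow from Corollary \ref{wm}. For sufficiency we verify (i) by the recursion of Martinelli and Olivieri \cite{MO1}, written here for general spins.

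Order configurations by the values $u_i$. The density of $\E_j(x',\cdot)$ with respect to $\E_j(x,\cdot)$ is a non-decreasing function of $u_j$ when $x\le x'$. So a maximal coupling of these two laws preserves the order. It fails with probability at most $C\sum_{k\in B(j,R)}(u_k(x')-u_k(x))$. Using it at every ring gives an ordered coupling $X_s\le X_s'$ of two copies of the dynamics, and the usual monotonicity properties of $P_t$ and $\E_\Lambda$.

Let $\varrho(t)=e^{-t}+\sup_i\osc(P_tu_i)$, which is non-increasing. The last ring at $j$ before time $2t$ occurs after time $t$, except with probability $e^{-t}$. Hence
\begin{equation}\label{dis}
\mathbb P\big(X_{2t}(j)\ne X'_{2t}(j)\big)\le C\varrho(t).
\end{equation}
Comparing an arbitrary initial configuration with $+$, we get $\delta(2t)\le C\varrho(t)$.

Let $\Lambda=B(i,L)$. Freezing the spins outside $\Lambda$ at $\pm$ gives
\[
\osc(P_tu_i)\le P_t^\Lambda u_i(+)-P_t^\Lambda u_i(-).
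\]
The dynamics in $\Lambda$ satisfies a Doeblin condition uniformly in $i$, so $\limsup_{t\to\infty}\varrho(t)\le\zeta(L)$ for every $L$. Thus $\varrho(t)\to0$.

Now let $X$ be stationary, let $X'$ start from $+$, and put $g=P_tu_i$. Let $\tilde X$ equal $X_{2t}$ on $\Lambda$ and $+$ elsewhere. If $X_{2t}$ and $X_{2t}'$ agree on $\Lambda$, then $g(X'_{2t})\le g(\tilde X)$. In any case $g(X'_{2t})\le g(\tilde X)+\varrho(t)$. By monotonicity,
\[
\mathbf Eg(\tilde X)\le\E_\Lambda g(+)\le\E_\Lambda P_t^\Lambda u_i(+)=\E_\Lambda u_i(+).
\]
With \eqref{dis} this gives $P_{3t}u_i(+)\le\E_\Lambda u_i(+)+CL^D\varrho(t)^2$. The corresponding lower bound holds for $-$, so
\[
\varrho(3t)\le\zeta(L)+CL^D\varrho(t)^2 .
\]
Taking $L=\lceil\varrho(t)^{-2/(2D+\kappa)}\rceil$ gives $\varrho(3t)\le C\varrho(t)^{1+\kappa/(2D+\kappa)}$. As $\varrho(t)\to0$, iteration shows that $\varrho$, and hence $\delta$, decays faster than any power.
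\end{proof}

\begin{corollary}
Let $\nu$ be a Gibbs measure of the nearest neighbour ferromagnetic Ising model on $\Z^D$, $D\ge2$, with inverse temperature $\beta$ and constant field $h$. Then $\nu$ satisfies the logarithmic Sobolev inequality {\rm(iv)} if and only if $h\ne0$ or $\beta<\beta_c$.
\end{corollary}

\begin{proof}
Take $\M=\{-1,1\}$ and $u(x)=x$. The bound $\zeta(L)\le Ce^{-cL}$ is known for $\beta<\beta_c$ \cite{ABF,Hi}, and for all $\beta$ when $h\ne0$ \cite{Ott}. In these cases Theorem \ref{ferro} applies. If $h=0$, uniqueness fails for $\beta>\beta_c$, and the two-point function does not decay exponentially at $\beta_c$ \cite{Si}. Either fact contradicts the conclusion of Corollary \ref{wm}.
\end{proof}

\begin{rem}
We have used boundedness of the interaction throughout. For interactions that are not ferromagnetic, we do not know whether weak mixing alone implies the statements of Theorem \ref{summary}.
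\end{rem}

\section{Appendix}

The passage to $IFI_2$ in the next lemma is the transportation argument of Barthe and Maurey \cite{BM}. We include it because our gradients are not Riemannian.

\begin{lemma}\label{BM}
Let $\pi$ be a probability measure on $\M$ or $\Omega$ such that
\begin{equation}\label{weak}
\U_2(\pi f)\le C_1\,\pi\big(\U_2(f)+|\nabla f|\big)
\end{equation}
for all test functions $0\le f\le1$. Then $\pi$ satisfies $IFI_2$, $LS_2$ and Cheeger's inequality, with constants depending only on $C_1$. Property \eqref{weak} follows from $IFI_2$, and it is preserved under a change of density bounded above and below.
\end{lemma}

\begin{proof}
The last sentence holds because $\U_2$ is concave and symmetric.

For a test function $f$ let $G(s)=\pi(f\le s)$, and let $\sigma$ be the image of $|\nabla f|\,\pi$ under $f$. Apply \eqref{weak} to $\min(1,(f-s)_+/\epsilon)$ and let $\epsilon\downarrow0$. This gives $\U_2(G(s))\le C_1\liminf\epsilon^{-1}\sigma([s,s+\epsilon])$, and hence
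\begin{equation}\label{coarea}
\U_2(G(s))\,ds\le C_1\,\sigma(ds).
\end{equation}
Cheeger's inequality follows, since $\U_2(G)\ge cG(1-G)$ and $2\int G(1-G)\,ds\ge\pi|f-\pi f|$.

Let $0\le f\le1$, and let $k$ be the non-decreasing function that carries the standard Gaussian measure $\gamma$ to the law of $f$. Since $\sigma\le\sup|\nabla f|\,dG$, inequality \eqref{coarea} shows that $k$ is Lipschitz. Its derivative vanishes on intervals of constancy, so $k'=\xi(k)$ almost everywhere for a Borel function $\xi\ge0$. Choose Borel functions $a,b\ge0$ with $a^2+b^2=1$ and $a\,\U_2+b\,\xi=(\U_2^2+\xi^2)^{1/2}$. By Bobkov's inequality for $\gamma$ \cite{Bo}, a change of variable and \eqref{coarea},
\begin{align*}
\U_2(\pi f)&\le\gamma\big(a(k)\,\U_2(k)+b(k)k'\big)
=\pi\big(a(f)\,\U_2(f)\big)+\int b(s)\,\U_2(G(s))\,ds\\
&\le\pi\big(a(f)\,\U_2(f)+C_1b(f)|\nabla f|\big)
\le\pi\sqrt{\U_2(f)^2+C_1^2|\nabla f|^2}.
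\end{align*}
Finally, $LS_2$ follows by Beckner's argument of applying $IFI_2$ to $\epsilon f^2$ and letting $\epsilon\to0$; see \cite{BL}.
\end{proof}

\end{document}
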